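\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\newcommand{\T}{\mathbb{T}}
\newcommand{\e}{\mathbf{e}}
\newcommand{\jp}[1]{\langle #1\rangle}
\newcommand{\Op}{\operatorname{Op}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\tG}{\widetilde{\Gamma}}

\subjclass[2020]{35Q35, 35Q86, 76B03, 76E05}
\keywords{3-D inviscid primitive equations, Planar helical flow, Gevrey well-posedness}

\title[Gevrey well-posedness of the inviscid primitive equations]{Gevrey-3 well-posedness for the 3-D inviscid primitive equations near the planar helical flow}
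\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the Cauchy problem for the 3-D inviscid primitive equations (hydrostatic Euler equations) on $\T^2\times(0,1)$, with or without rotation. Classical solutions without symmetry have so far been constructed only from analytic data. We prove that every datum of Gevrey class $3$ with
$$
\|u_0-(\sin\kappa z,\cos\kappa z)\|_{C^{10}}\leq\varepsilon_0(\kappa),\qquad 0<\kappa<\pi,
$$
generates a unique local solution. The Gevrey norm may be arbitrarily large. When the Coriolis parameter is not zero the index $3$ is optimal: the equations linearized at the planar helical flow are ill-posed in every Gevrey class of larger index.
\end{abstract}

\maketitle
\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

The subject of this paper is the system of three dimensional inviscid primitive equations, also called hydrostatic Euler equations, in the layer $\{(x,z): x\in\T^2,\ 0<z<1\}$,
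\begin{equation}\label{PE}
\begin{cases}
\partial_tu+u\cdot\nabla u+u_3\partial_zu+\Omega u^\perp+\nabla p=0,\qquad \partial_zp=0,\\
\nabla\cdot u+\partial_zu_3=0,\qquad u_3|_{z=0,1}=0,\\
u(0,x,z)=u_0(x,z).
\end{cases}
\end{equation}
Here $\T=\mathbb R/2\pi\mathbb Z$, $u=(u_1,u_2)$ is the horizontal velocity, $u_3$ the vertical velocity, $\nabla=\nabla_x$, $u^\perp=(-u_2,u_1)$, and $\Omega\in\mathbb R$ is the Coriolis parameter. All data are assumed to satisfy the compatibility condition $\nabla\cdot\int_0^1u_0\,dz=0$. The system has the exact solution
\begin{equation}\label{helical}
U^*(t,z)=\big(\sin(\kappa z+\Omega t),\cos(\kappa z+\Omega t)\big),\qquad u_3=p=0,
\end{equation}
the \emph{planar helical flow}. We write $U_0^*=U^*(0,\cdot)$. Our aim is to find out how much regularity is needed to solve \eqref{PE} near this flow.

\subsection{Background and previous works}

The question of existence and uniqueness for \eqref{PE} was raised by P.-L. Lions \cite[Section 4.6]{Lions}. The difficulty is that $u_3=-\int_0^z\nabla\cdot u$ has one horizontal derivative less than $u$. Kukavica, Temam, Vicol and Ziane \cite{KTVZ} proved local well-posedness for analytic data, and Ghoul, Ibrahim, Lin and Titi \cite{GILT} studied the effect of rotation on the life-span of analytic solutions. For general data analyticity cannot be relaxed, because certain shear flows have unstable modes whose growth rate is proportional to the frequency. See Renardy \cite{Renardy}, Han-Kwan and Nguyen \cite{HN}, and Ibrahim, Lin and Titi \cite{ILT}. Smooth solutions may blow up \cite{CINT}, and weak solutions are not unique \cite{BMT,CM}.

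Below analytic regularity one therefore needs a stability condition. In two dimensions this is the local Rayleigh condition $\partial_z^2u_0\neq0$. Under it Brenier \cite{Brenier} and Masmoudi and Wong \cite{MW} proved well-posedness in finite regularity; see also \cite{Grenier,KMVW}. For the two dimensional hydrostatic Navier--Stokes equations, convexity gives well-posedness in Gevrey classes \cite{GIM,GMV,WW}.

The Rayleigh condition cannot be carried over to three dimensions. A wave with horizontal direction $\e$ sees the profile $\e\cdot u_0(x,\cdot)$, and at every point there is a direction with $\e\cdot\partial_z^2u_0=0$. To our knowledge, apart from data with a symmetry that lowers the dimension, no class of non-analytic data was known for which \eqref{PE} is well-posed.

The planar helical flow was studied by Feng, Shi and Wang \cite{FSW} as a mixing flow, and by Shi and Wang \cite{SW} as a solution of the Navier--Stokes equations. The observation behind \cite{SW} is that every horizontal Fourier mode sees a translate of the same sine profile. One modified inner product, taken from the work of Li, Wei and Zhang \cite{LWZ} on the Kolmogorov flow, then controls all directions at once. Moreover, a suitable combination of the two linearized unknowns is simply transported. We use this idea to replace the Rayleigh condition.

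\subsection{Main problem and result}

The problem is whether the analyticity assumption for \eqref{PE} can be removed on an open set of three dimensional data and, if so, what the optimal Gevrey class is. For the Prandtl equation the analogous problem has the answer $2$, by \cite{DG,GD}.

A function on $\T^2\times[0,1]$ belongs to $G^\sigma$ if $\|\partial^\alpha_{x,z}f\|_{L^\infty}\leq C^{|\alpha|+1}|\alpha|!^\sigma$ for all $\alpha$. A \emph{$G^3$ solution} is a $C^1$ solution which satisfies this bound with $\sigma=3$, uniformly in time. For $f=\sum_{\xi\in\mathbb Z^2}\hat f(\xi,z)e^{i\xi\cdot x}$ we set
\begin{equation}\label{norm}
|f|_{\sigma,r}=\sum_{\xi\in\mathbb Z^2}e^{r\jp\xi^{1/\sigma}}\|\hat f(\xi,\cdot)\|_{H^{12}(0,1)},\qquad |f|_r=|f|_{3,r}.
\end{equation}
If $f\in G^3$, then $|f|_r<\infty$ for some $r>0$.

\begin{theorem}\label{thm1}
For every $0<\kappa<\pi$ there is $\varepsilon_0=\varepsilon_0(\kappa)>0$ with the following property. Let $\Omega\in\mathbb R$ and $r,A>0$. There are $T,C_0>0$, depending only on $\kappa,\Omega,r,A$, such that for every $u_0\in G^3$ with
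$$
\|u_0-U_0^*\|_{C^{10}}\leq\varepsilon_0,\qquad |u_0|_{3,r}\leq A,
$$
the system \eqref{PE} has exactly one $G^3$ solution on $[0,T]$. For two such data,
\begin{equation}\label{Lip}
\sup_{0\leq t\leq T}\|u(t)-\tilde u(t)\|_{H^1}\leq C_0|u_0-\tilde u_0|_{3,r}.
\end{equation}
\end{theorem}

The second result shows that the index $3$ in this statement cannot be increased.

\begin{theorem}\label{thm2}
Let $0<\kappa<\pi$ and $\Omega\neq0$. There are a unit vector $\e$, parallel to a vector of $\mathbb Z^2$, and a function $\phi(z)\in G^3$ of mean zero with the following property. Let $T>0$ and $\tau<1/3$. For all large $k$ with $k\e\in\mathbb Z^2$, the solution $\dot u$ of the linearization of \eqref{PE} at $U^*$ with datum $e^{ik\e\cdot x}\phi(z)\e$ satisfies
$$
\sup_{0\leq t\leq T}\|\dot u(t)\|_{L^2}\geq\exp(k^\tau).
$$
In particular, if $|\cdot|_{3,r}$ is replaced in \eqref{Lip} by $|\cdot|_{\sigma,r'}$ with $\sigma>3$, the inequality fails near $U_0^*$ for all $r',T,C_0$.
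\end{theorem}

Theorem \ref{thm1} requires smallness only in a norm of finite regularity, and it includes the case $\Omega=0$. Optimality is meant in the sense of linear ill-posedness and failure of Lipschitz dependence. We prove it for every $\Omega\neq0$. We do not prove that the index $3$ is also optimal when $\Omega=0$.

\subsection{Ideas and sketch of the proof}

We replace $z$ by a Lagrangian label $a$, as in \cite{Brenier,Zakharov}, and denote $\partial_a$ by a prime. Let $D=\partial_t+v\cdot\nabla$ be the material derivative and $\Gamma=[\partial_a,D]=v'\cdot\nabla$. If $Z$ is the vertical displacement caused by a perturbation and $w=DZ$, the linearized equation is roughly
\begin{equation}\label{model}
Dw''-v''\cdot\nabla w=(SZ)',
\end{equation}
where $S$ is an operator of order one in $x$. The left side is the hydrostatic Rayleigh operator. The right side comes from vortex stretching.

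For the left side we use the idea of \cite{SW}. For the helical flow, $\e\cdot v''=-\kappa^2\e\cdot v$ in every direction. Hence the quadratic form $\kappa^{-2}-(-\partial_a^2)^{-1}$ is conserved, and it is positive when $\kappa<\pi$. This is also the form in Arnold's second stability theorem \cite{Arnold}. We deform it into a symmetrizer in the sense of Friedrichs and Lax \cite{FL} for all nearby profiles. As in \cite{SW}, the second unknown, here $Z$, is controlled through a combination with $w''$ that is simply transported. Near the inflection point this combination needs a singular integral, in the spirit of the wave operator of \cite{LWZ} and the Riemann invariants of Teshukov \cite{Teshukov}.

The right side of \eqref{model} is the main difficulty. At frequency $k$ and growth rate $\gamma$, a derivative $\partial_a$ applied to $Z$ costs $k/\gamma$. A direct estimate thus needs $\gamma\gg k^{1/2}$ and only gives the Gevrey class $2$. The new point is the decomposition
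$$
Z=\Gamma\varphi+Z_{\rm reg},
$$
where $\partial_a$ costs only $k^{1/3}$ on $Z_{\rm reg}$ and on $D\varphi$. The contribution of $\Gamma\varphi$ is then removed by the change of unknown $w\mapsto w+\frac12S\varphi$, and $\gamma\gg k^{1/3}$ suffices. The resulting linear estimate loses finitely many derivatives. This is harmless, because in Gevrey classes the remainder in Bony's decomposition \cite{Bony} gains radius, a fact used for instance in \cite{BM}.

Section \ref{sec2} contains the notation and the operator calculus. In Section \ref{sec3} we estimate \eqref{model}. In Section \ref{sec4} we prove Theorem \ref{thm1}. Theorem \ref{thm2} is proved in Appendix \ref{secA}.

\section{Preliminaries}\label{sec2}

\subsection{The semi-Lagrangian formulation}

Let $z=H(t,x,a)$ be the material surface with $H(0,x,a)=a$. Put $v=u(t,x,H)$ and $h=H'$. Then \eqref{PE} becomes
\begin{equation}\label{SL}
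\partial_tv+v\cdot\nabla v+\Omega v^\perp+\nabla p=0,\qquad
\partial_th+\nabla\cdot(hv)=0,\qquad \int_0^1h\,da=1,
\end{equation}
with $p=p(t,x)$ and $(v,h)(0)=(u_0,1)$. The constraint gives $\nabla\cdot\int_0^1hv\,da=0$ and
\begin{equation}\label{pressure}
-\Delta p=\nabla\cdot\int_0^1\big(\nabla\cdot(hv\otimes v)+\Omega hv^\perp\big)da .
\end{equation}
Conversely, a solution of \eqref{SL} with $h>0$ gives a solution of \eqref{PE} through $H=\int_0^ah$, $u(t,x,H)=v$ and $u_3(t,x,H)=\partial_tH+v\cdot\nabla H$.

We use the following facts \cite{Komatsu1,Komatsu2}. The class $G^3$ is stable under composition and under inversion of diffeomorphisms. The flow of a vector field that is continuous in $t$ and uniformly $G^3$ in space is uniformly $G^3$. Thus both changes of variables preserve $G^3$ solutions.

\subsection{Notations}

We write $K$ for the Fourier multiplier $\jp\xi=(1+|\xi|^2)^{1/2}$. Fix an even function $\varpi\in C_c^\infty(\mathbb R^2)$, equal to $1$ for $|\eta|\leq10^{-4}$ and to $0$ for $|\eta|\geq10^{-3}$. Define
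$$
T_bf=\sum_{\xi,\eta}\varpi(\eta/\jp\xi)\hat b(\eta)\hat f(\xi)e^{i(\xi+\eta)\cdot x},\qquad
\mathcal R(b,f)=bf-T_bf-T_fb .
$$

\begin{lemma}\label{para}
There are absolute constants $C$ and $c_*\in(0,1/10)$ such that
$$
|bf|_r\leq C|b|_r|f|_r,\qquad |T_bf|_r\leq C|b|_{r/2}|f|_r,\qquad
|\mathcal R(b,f)|_r\leq C|b|_{(1-3c_*)r}|f|_{(1-3c_*)r}.
$$
\end{lemma}

\begin{proof}
The space $H^{12}(0,1)$ is an algebra and $\jp\xi^{1/3}$ is subadditive, which gives the first bound. The second follows from
\begin{equation}\label{concave}
\big|\jp{\xi+\eta}^{1/3}-\jp\xi^{1/3}\big|\leq\tfrac12|\eta|\jp\xi^{-2/3}\leq\tfrac18|\eta|^{1/3}
\qquad\text{for }|\eta|\leq\jp\xi/10 .
\end{equation}
On the support of the multiplier of $\mathcal R$ the quantities $\jp\xi$ and $\jp\eta$ are comparable. There $(\jp\xi+\jp\eta)^{1/3}\leq(1-3c_*)(\jp\xi^{1/3}+\jp\eta^{1/3})$, which gives the third.
\end{proof}

Fix $\rho>0$ and put $\rho_1=(1-2c_*)\rho$. For $\beta\geq1$ and $0<T\leq c_*\rho/\beta$, let $X^s$ be the space with norm
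$$
\|f\|_s=\|\cM_sf\|_{L^2((0,T)\times\T^2\times(0,1))},\qquad \cM_s=e^{(\rho-\beta t)K^{1/3}}K^s .
$$
Only indices $|s|\leq30$ are used in the estimates.

Until the end of Section \ref{sec41}, $(v,h)$ are given real functions which satisfy, for $0\leq t\leq T$,
\begin{equation}\label{hyp}
\begin{gathered}
\int_0^1h\,da=1,\qquad \sum_{i\leq3}|\partial_t^i(v,h)|_{3\rho/4}\leq M,\\
\|v-U_0^*\|_{C^{10}}+\|h-1\|_{C^{10}}+|h-1|_{3\rho/4}\leq4\varepsilon_0 .
\end{gathered}
\end{equation}
They need not solve any equation. By a Neumann series, $1/h$ obeys bounds of the same kind as $h$. We set
$$
D=\partial_t+E+T_v\cdot\nabla,\qquad \Gamma=[\partial_a,D]=T_{v'}\cdot\nabla,\qquad E=\lambda_0\frac{\epsilon K^2}{1+\epsilon K},
$$
with $\lambda_0\geq1$ and $\epsilon\in[0,1]$. The damping $E$ serves only to construct approximate solutions.

The constants in $\lesssim$ may depend on $\kappa,\Omega,\rho,M,\lambda_0$, but \emph{never on $\beta$, $T$ or $\epsilon$}. The parameter $\beta$ is large compared with these constants. We call a function \emph{regular} if it belongs to every $X^s$, together with those of its $(t,a)$-derivatives that occur in the argument.

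\subsection{The operator calculus and energy inequalities}

Let $\Psi^m$ be the class of operators $Bf=\sum_{\xi,\eta}b(t,a,\eta,\xi)\hat f(\xi)e^{i(\xi+\eta)\cdot x}$, where $b$ is smooth in $\xi\in\mathbb R^2$, is supported in $|\eta|\leq\jp\xi/10$, and satisfies
$$
|\partial_\xi^\alpha b|\leq C_{\alpha,n}\jp\xi^{m-|\alpha|}\jp\eta^{-n}e^{-\rho|\eta|^{1/3}/2}\qquad\text{for all }\alpha,n .
$$
The same bounds are required for the $(t,a)$-derivatives of $b$ that we use. These never involve more than three $t$-derivatives and five $a$-derivatives of $(v,h)$, so \eqref{hyp} controls them. All operators below are sums of products of fewer than fifty paraproducts and Fourier multipliers, so the support condition always holds.

Thus $K^m\in\Psi^m$, $E\in\Psi^1$ uniformly in $\epsilon$, and $T_b\in\Psi^0$ for every \emph{coefficient} $b$, by which we mean a product of derivatives of $v$, $h$ and $1/h$. In formulas, $\Psi^mf$ stands for $Bf$ with some $B\in\Psi^m$.

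\begin{lemma}\label{calc}
Let $B\in\Psi^m$, $\tilde B\in\Psi^{\tilde m}$, and let $b,\tilde b$ be coefficients.
\begin{enumerate}
\item[(i)] $\|Bf\|_s\lesssim\|f\|_{s+m}$.
\item[(ii)] $B\tilde B\in\Psi^{m+\tilde m}$, and $[B,\tilde B]\in\Psi^{m+\tilde m-1}$ if one of the two is scalar. Moreover $[D,B]\in\Psi^m$ and $T_bT_{\tilde b}-T_{b\tilde b}\in\Psi^{-1}$.
\item[(iii)] $\cM_sT_b\cM_s^{-1}-b$ is of order $-2/3$ on the Sobolev spaces of $\T^2$, uniformly in $(t,a)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (i) follows from \eqref{concave} and Young's inequality. The symbol of a product is $\sum_{\eta_1+\eta_2=\eta}b_1(\eta_1,\xi+\eta_2)b_2(\eta_2,\xi)$. It has the required decay because $|\eta|^{1/3}$ is subadditive. Replacing $\xi+\eta_2$ by $\xi$ makes an error of one order less, which gives the commutator statements. The symbol of $T_bT_{\tilde b}-T_{b\tilde b}$ only contains terms with $|\eta_1|+|\eta_2|\gtrsim\jp\xi$. This proves (ii). By \eqref{concave}, the symbol of the operator in (iii) is bounded by $C|\hat b(\eta)|\,|\eta|\jp\xi^{-2/3}e^{\rho|\eta|^{1/3}/8}$.
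\end{proof}

Let $R$ be the inverse of $D$ with zero initial value. For a constant $\Lambda$ let $\tG=\Lambda K^{2/3}+\Gamma$.

\begin{lemma}\label{inverse}
If $\beta$ and $\Lambda$ are large, then $\tG$ is invertible for each $(t,a)$ and
$$
\beta\|Rf\|_{s+1/3}\lesssim\|f\|_s,\qquad \Lambda\|\tG^{-1}f\|_{s+2/3}\lesssim\|f\|_s,
$$
with constants independent of $\Lambda$.
\end{lemma}

\begin{proof}
By Lemma \ref{calc}(iii), the conjugate of $D$ by $\cM_{s+1/6}$ is $\partial_t+\beta K^{1/3}+E+v\cdot\nabla$ plus an operator of order $1/3$. Hence $F=\cM_{s+1/6}Rf$ satisfies
$$
\tfrac12\tfrac{d}{dt}\|F\|_{L^2}^2+(\beta-C)\|K^{1/6}F\|_{L^2}^2\leq\|\cM_sf\|_{L^2}\|K^{1/6}F\|_{L^2}.
$$
Integration in time gives the first bound. Likewise the conjugate of $\tG$ by $\cM_{s+1/3}$ has real part at least $(\Lambda-C)K^{2/3}$, which gives the second. The same inequalities hold for Galerkin truncations, so both inverses exist.
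\end{proof}

We need two more norms, in which $\Gamma$ counts as an operator of order $2/3$ and $\partial_a$ as one of order $1/3$:
$$
\|f\|_{\cY^s}=\inf_{f=f_0+\Gamma f_1}\big(\|f_0\|_s+\|f_1\|_{s+2/3}\big),\qquad
\|f\|_{\cV^s}=\|f\|_s+\|\Gamma f\|_{s-2/3}+\|f'\|_{s-1/3}.
$$

\begin{lemma}\label{spaces}
A scalar $B\in\Psi^m$ is bounded from $\cY^{s+m}$ to $\cY^s$ and from $\cV^{s+m}$ to $\cV^s$. Moreover
$$
\beta\|Rf\|_{\cY^{s+1/3}}\lesssim\|f\|_{\cY^s},\qquad
\beta\|Rf\|_{\cV^{s+1/3}}\lesssim\|f\|_{\cV^s},\qquad
\|f\|_{s-1/3}+\|\tG^{-1}f\|_{s+2/3}\lesssim\|f\|_{\cY^s}.
$$
\end{lemma}

\begin{proof}
The statements on $B$ follow from $[B,\Gamma],B'\in\Psi^m$. Next,
$$
\Gamma R-R\Gamma=R[D,\Gamma]R,\qquad (Rf)'=R(f'-\Gamma Rf).
$$
Since $[D,\Gamma]\in\Psi^1$, Lemma \ref{inverse} shows that $R[D,\Gamma]R$ maps $X^{s+1/3}$ to $X^s$ with norm $O(\beta^{-2})$. This gives the two bounds on $R$. The last bound follows from $\Gamma\in\Psi^1$ and $\tG^{-1}\Gamma=1-\Lambda\tG^{-1}K^{2/3}$.
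\end{proof}

\section{Estimate for the linearized equation}\label{sec3}

In the variable $a$, the Rayleigh operator is
\begin{equation}\label{defL}
\cL w=D(w''+T_\mu w')-T_\nu\cdot\nabla w,\qquad \mu=-h'/h,\quad \nu=v''+\mu v' .
\end{equation}
We first construct a symmetrizer for it, then estimate it, and finally add the stretching term.

\subsection{Symmetrizer of the linearized operator}

Fix $(t,x)$ and $\e=(\cos\alpha,\sin\alpha)$. Put $V=\e\cdot v$ and $n=\e\cdot\nu=h(V'/h)'$. Let $G$ be the inverse of $-(\partial_a^2+\mu\partial_a)=-h\partial_ah^{-1}\partial_a$ with Dirichlet conditions. On $L^2(0,1)^2$ consider the bounded operator
$$
\mathbb A(t,x,\alpha)=\begin{pmatrix}L&0\\ G&V\end{pmatrix},\qquad L=V+nG .
$$

\begin{lemma}\label{symm}
If $\varepsilon_0$ is small depending on $\kappa$, there are bounded self-adjoint operators $\mathbb S(t,x,\alpha)$ and $\mathbb S_*(\alpha)$ such that $\mathbb S\mathbb A$ is self-adjoint and, in operator norm,
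$$
\mathbb S_*\geq c_\kappa>0,\qquad \|\mathbb S_*\|_{C^5_\alpha}\leq C_\kappa,\qquad
\|\mathbb S-\mathbb S_*\|_{C^5_{x,\alpha}}\leq C_\kappa\varepsilon_0,\qquad \|\partial_t\mathbb S\|_{C^3_x}\lesssim1 .
$$
\end{lemma}

\begin{proof}
By a partition of unity in $\alpha$ it suffices to work near one angle $\alpha_0$. For $(v,h)=(U_0^*,1)$ we have
$$
V=\sin(\kappa a+\alpha),\qquad n=-\kappa^2V .
$$
As $\kappa<\pi$, the function $\sin(\kappa a+\alpha_0)$ has either no zero in $[0,1]$ (Case 1) or exactly one zero $a_0$ (Case 2). The operator $\mathbb S_*$ will be the result of the following construction for $(U_0^*,1)$.

\medskip
\noindent{\bf Step 1. The inner product.} In Case 1 put $c=0$. In Case 2 extend $v-U_0^*$ and $h-1$ beyond $[0,1]$ by a fixed linear extension operator. Then $n$ has a simple zero $a_1(t,x,\alpha)$ near $a_0$ and no other zero in $[0,1]$, and we put $c=V(a_1)$. In both cases
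$$
g=-(V-c)/n
$$
is bounded on $[0,1]$. In Case 2 one sees this by dividing numerator and denominator by $a-a_1$. The operator $G$ is self-adjoint in $L^2(da/h)$, and so is
$$
(g-G)(L-c)=g(V-c)-(V-c)G-G(V-c)-GnG .
$$
Therefore $S_1=h^{-1}(g-G)$ and $S_1L$ are self-adjoint in $L^2(da)$. For the helical flow, $S_1=\kappa^{-2}-G\geq\kappa^{-2}-\pi^{-2}>0$.

\medskip
\noindent{\bf Step 2. The transported combination.} We look for a bounded operator $\mathcal W$ with
\begin{equation}\label{wave}
\mathcal WL-V\mathcal W=G .
\end{equation}
In Case 1, multiplication by $1/n$ is a solution. In Case 2 let $\vartheta(a)$ be a fixed cut-off, equal to $1$ near $a_0$, with small support. For $a\in\operatorname{supp}\vartheta$ and $b\in[0,1]$ the kernel
$$
\mathsf k(a,b)=h(b)\Big(\frac{b-a}{V(b)-V(a)}\Big)^2
$$
has no singularity, because $\sin(\kappa(b-a_0))/(b-a_0)$ does not vanish on $[0,1]$. Define
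$$
\mathcal HF(a)={\rm p.v.}\!\int_0^1\frac{\mathsf k(a,b)}{b-a}\bar F(a,b)\,db,\qquad
\bar F(a,b)=\frac1{b-a}\int_a^b\frac Fh,
$$
$$
d(a)=\lim_{\delta\to0}\Big(\int_{|b-a|>\delta}\frac{\mathsf k(a,b)}{(b-a)^2}\,db-\frac{2\mathsf k(a,a)}\delta\Big).
$$
An integration by parts gives
$$
\mathcal HF(a)={\rm p.v.}\!\int_0^1\frac{\mathsf k(a,b)F(b)}{h(b)(b-a)}\,db+\int_0^1\partial_b\mathsf k\,\bar F\,db-\big[\mathsf k\bar F\big]_{b=0}^{b=1}.
$$
The Hilbert transform and the maximal function are bounded on $L^2$, so the norm of $\vartheta\mathcal H$ is at most $C\|\mathsf k\|_{C^1}$.

By Taylor's formula,
$$
d(a)=-\frac{\mathsf k(a,a)}{a(1-a)}+\partial_b\mathsf k(a,a)\log\frac{1-a}a+d_1(a),
$$
where $d_1$ is continuous and bounded by $\|\mathsf k\|_{C^2}$. Thus $a(1-a)d(a)$ is continuous, and it is negative at $a=0,1$. For the helical flow with $\alpha=\alpha_0$ and $0<a_0<1$,
$$
d(a_0)=-\frac{\cot\kappa a_0+\cot\kappa(1-a_0)}\kappa=-\frac{\sin\kappa}{\kappa\sin\kappa a_0\,\sin\kappa(1-a_0)}<0 .
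$$
Consequently $a(1-a)d$ stays away from zero on the support of $\vartheta$, if this support is small enough.

Now let $q$ be smooth and $w=Gq$. Fix $a$ and put $F=(L-V(a))q$. Then $F/h=\big(h^{-1}(V'w-(V-V(a))w')\big)'$, and hence
$$
\frac{\mathsf k(a,b)}{b-a}\bar F(a,b)=-\partial_b\Big(\frac{w(b)}{V(b)-V(a)}\Big)-\frac{V'(a)w(a)}{h(a)}\,\frac{\mathsf k(a,b)}{(b-a)^2}.
$$
We integrate over $|b-a|>\delta$. Since $w(0)=w(1)=0$, the first term gives $2w(a)/(\delta V'(a))+O(\delta)$. This cancels the divergent part of the second term. We obtain $\mathcal HL-V\mathcal H=-(V'd/h)G$. Therefore \eqref{wave} is solved by
$$
\mathcal W=\frac{1-\vartheta}n-\frac{\vartheta h}{V'd}\,\mathcal H .
$$

\medskip
\noindent{\bf Step 3. The symmetrizer.} Let $P=\left(\begin{smallmatrix}1&0\\-\mathcal W&1\end{smallmatrix}\right)$. By \eqref{wave}, $P\mathbb A=\operatorname{diag}(L,V)P$. So $\mathbb S=P^*\operatorname{diag}(S_1,1)P$ has the required symmetry, and $\mathbb S_*$ is positive by Step 1.

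The formulas for $g$ and $\mathcal W$, including the $C^2$ norm of $\mathsf k$, involve at most three $a$-derivatives of $(v,h)$. Their denominators stay away from zero. Differentiating them with respect to the parameters and using \eqref{hyp} gives the remaining bounds.
\end{proof}

\subsection{The estimate for the Rayleigh operator}

\begin{lemma}\label{ray}
If $w$ is regular and vanishes at $a=0,1$ and at $t=0$, then
$$
\beta\big(\|w''\|_{-1}+\|Rw\|_0\big)\lesssim\|\cL w\|_{-4/3}.
$$
\end{lemma}

\begin{proof}
Let $q=w''+T_\mu w'$. The operator $T_\mu$ has norm at most $C\varepsilon_0$, with $C$ absolute. By Poincar\'e's inequality, $w$, $w'$ and $w''$ are therefore bounded by $q$ in each weighted norm, at each time. Put
$$
\tilde w=\cM_{-7/6}w,\qquad \tilde q=\cM_{-7/6}q,\qquad W=(\tilde q,\ i\cM_{-1/6}Rw).
$$
By Lemma \ref{calc}(iii), $\tilde w=-G\tilde q$ up to a term of order $-2/3$ in $\tilde q$. We conjugate the equations $Dq-T_\nu\cdot\nabla w=\cL w$ and $DRw=w$, and get
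\begin{equation}\label{system}
\partial_tW+\gamma W+\mathcal AW=(\cM_{-7/6}\cL w,0)+O,\qquad \|K^{-1/6}O\|_{L^2}\lesssim\|K^{1/6}W\|_{L^2}.
\end{equation}
Here $\gamma=\beta K^{1/3}+E$ and $\mathcal A=\Op(i|\xi|\mathbb A)$. We use $\Op(\mathbb B)W=\sum_\xi e^{i\xi\cdot x}\mathbb B(t,x,\xi)\hat W(\xi)$, and $\alpha$ is the angle of $\xi$, with $\alpha=0$ for $\xi=0$.

Let $\mathcal S$ be the self-adjoint part of $\Op(\mathbb S)$. The matrix entry of $\Op(\mathbb B)$ from frequency $\xi$ to $\xi+\eta$ is $\hat{\mathbb B}(\eta,\xi)$. That of its adjoint is $\widehat{\mathbb B^*}(\eta,\xi+\eta)$. Schur's test gives three facts.

First, the entries of $\mathcal S-\Op(\mathbb S_*)$ are bounded by $C_\kappa\varepsilon_0\jp\eta^{-4}$, and $\gamma(\xi+\eta)\leq C\jp\eta^2\gamma(\xi)$. So $\mathcal S$ and $\gamma^{-1/2}\mathcal S\gamma^{1/2}$ differ from $\Op(\mathbb S_*)$ by at most $C_\kappa\varepsilon_0$ in norm. For small $\varepsilon_0$,
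$$
\jp{\mathcal SW,W}\geq\tfrac12c_\kappa\|W\|_{L^2}^2,\qquad
\re\jp{\mathcal S\gamma W,W}\geq\tfrac12c_\kappa\beta\|K^{1/6}W\|_{L^2}^2 .
$$

Second, $\partial_t\mathcal S$ is bounded on $L^2$.

Third, $\mathcal S\mathcal A+\mathcal A^*\mathcal S$ is bounded on $L^2$. Indeed, the Fourier coefficients of $\mathbb S$, $\mathbb A$ and their first $\alpha$-derivatives are $O(\jp\eta^{-4})$, and $|\xi|\,|\e(\xi+\eta)-\e(\xi)|\leq2|\eta|$. Up to a bounded operator we may therefore freeze all frequency arguments at the input frequency. What remains is $\Op\big(i|\xi|(\mathbb S\mathbb A-\mathbb A^*\mathbb S)\big)=0$.

Now \eqref{system} yields
$$
\frac d{dt}\jp{\mathcal SW,W}+(c_\kappa\beta-C)\|K^{1/6}W\|_{L^2}^2\lesssim\|\cM_{-4/3}\cL w\|_{L^2}\|K^{1/6}W\|_{L^2}.
$$
Since $W(0)=0$, integration in time gives the result.
\end{proof}

\subsection{The estimate with the stretching term}

The next proposition is the place where the index $3$ is reached.

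\begin{proposition}\label{key}
Let $S\in\Psi^1$ be scalar. Let $Z$ be regular and vanish at $a=0,1$. Put $w=DZ$, and assume $Z=w=0$ at $t=0$. Then
\begin{equation}\label{defN}
N:=\|Z\|_0+\|w'\|_{-1}+\|w''\|_{\cY^{-1}}\lesssim\beta^{-1}\|\cL w-(SZ)'\|_{-4/3}.
\end{equation}
\end{proposition}

\begin{proof}
The proof has four steps.

\medskip
\noindent{\bf Step 1. The decomposition of $w$.} Let $J=K^{2/3}-\partial_a^2$ with Dirichlet conditions. Then
\begin{equation}\label{ell}
\|f\|_{s+2/3}+\|f'\|_{s+1/3}+\|f''\|_s\lesssim\|Jf\|_s .
\end{equation}
Define $\psi$ and $\chi$ by
\begin{equation}\label{decw}
J\psi=K^{2/3}Z,\qquad w=D\psi+\tG\chi .
\end{equation}
Both vanish at $a=0,1$, and $\psi$ vanishes at $t=0$. By \eqref{ell},
\begin{equation}\label{psi}
\|\psi\|_0+\|\psi'\|_{-1/3}+\|\psi''\|_{-2/3}\lesssim N .
\end{equation}
Since $Z-\psi=-K^{-2/3}\psi''$, we have $K^{2/3}\tG\chi=-D\psi''+\Psi^0\psi''$. We also have $(\tG\chi)''=w''-D\psi''-2\Gamma\psi'-\Gamma'\psi$. The terms $D\psi''$ cancel in the difference:
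$$
J\tG\chi=-w''+2\Gamma\psi'+\Gamma'\psi+\Psi^0\psi'' .
$$
By \eqref{psi}, the right side is $O(N)$ in $\cY^{-1}$. Furthermore,
$$
\tG J\chi=J\tG\chi-[K^{2/3},\Gamma]\chi+2\Gamma'\chi'+\Gamma''\chi .
$$
By \eqref{ell}, the last three terms are bounded in $X^{-1}$ by $C\|J\chi\|_{-1/3}$. Lemmas \ref{inverse} and \ref{spaces} give
$$
\|J\chi\|_{-1/3}\leq CN+C\Lambda^{-1}\|J\chi\|_{-1/3},
$$
with $C$ independent of $\Lambda$. We now fix $\Lambda$ large, independently of $\beta$, and conclude that
\begin{equation}\label{chi}
\|\chi\|_{1/3}+\|\chi'\|_0+\|\chi''\|_{-1/3}\lesssim N .
\end{equation}

\medskip
\noindent{\bf Step 2. The decomposition of $Z$.} Let $\varphi=R\chi$, so that $\|\varphi\|_{2/3}\lesssim N/\beta$. Applying $R$ to the second equation in \eqref{decw}, we find
\begin{equation}\label{decZ}
Z=\Gamma\varphi+Z_{\rm reg},\qquad Z_{\rm reg}=\psi+\Lambda K^{2/3}\varphi-R[D,\tG]\varphi .
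\end{equation}
As $[D,\tG]\in\Psi^1$, we have $\|Z_{\rm reg}\|_0\lesssim N$. Hence $\|\Gamma\varphi\|_0\lesssim N$, which is one third of a derivative better than what the bound on $\varphi$ gives. Next,
$$
D\varphi'=\chi'-\Gamma\varphi,\qquad D\varphi''=\chi''-2\Gamma\varphi'-\Gamma'\varphi .
$$
The first right side is $O(N)$ in $X^0$, so $\varphi'$ is $O(N/\beta)$ in $X^{1/3}$. Then the second right side is $O(N)$ in $\cY^{-1/3}$. Thus
\begin{equation}\label{phi}
\|\varphi\|_{2/3}+\|\varphi'\|_{1/3}+\|\varphi''\|_{\cY^0}\lesssim N/\beta,\qquad \|\varphi\|_{\cV^{2/3}}\lesssim N .
\end{equation}
By Lemma \ref{spaces}, the last two terms of $Z_{\rm reg}$ are $O(N)$ in $\cV^0$. Together with \eqref{psi}, this gives
\begin{equation}\label{reg}
\|Z_{\rm reg}\|_0+\|Z_{\rm reg}'\|_{-1/3}\lesssim N .
\end{equation}

\medskip
\noindent{\bf Step 3. The change of unknown.} Let $w_1=-\frac12S\varphi$. It vanishes at $a=0,1$ and at $t=0$. By \eqref{phi},
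\begin{equation}\label{w1}
\|Rw_1\|_0+\|w_1\|_{-1/3}+\|w_1'\|_{-2/3}+\|w_1''\|_{\cY^{-1}}\lesssim N/\beta .
\end{equation}
From $Dw_1''=(Dw_1)''-2(\Gamma w_1)'+\Gamma'w_1$ and \eqref{defL} we get
$$
\cL w_1=-2(\Gamma w_1)'+(Dw_1)''+T_\mu(Dw_1)'+\Psi^1w_1+\Psi^0w_1' .
$$
Here $-2Dw_1=S\chi+[D,S]\varphi$. By \eqref{chi}, \eqref{phi} and \eqref{w1}, every term on the right except the first is $O(N)$ in $X^{-4/3}$. By \eqref{decZ}, the first term equals
$$
(\Gamma S\varphi)'=(SZ)'-(SZ_{\rm reg})'+([\Gamma,S]\varphi)' .
$$
Since $[\Gamma,S]\in\Psi^1$, the bounds \eqref{phi} and \eqref{reg} give $\|\cL w_1-(SZ)'\|_{-4/3}\lesssim N$.

\medskip
\noindent{\bf Step 4. The estimate of $N$.} We apply Lemma \ref{ray} to $w-w_1$, use Poincar\'e's inequality for $(w-w_1)'$, and add \eqref{w1}. As $Z=Rw$, we obtain
$$
\beta N\lesssim\|\cL w-(SZ)'\|_{-4/3}+N .
$$
For large $\beta$ the last term is absorbed.
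\end{proof}

\section{Nonlinear well-posedness}\label{sec4}

\subsection{The estimates of velocity and pressure}\label{sec41}

The paralinearization of \eqref{SL} is
\begin{equation}\label{lin}
\begin{cases}
D\dot v+B_1\dot v+\nabla\dot p=F_1,\qquad \dot p'=0,\\
D\dot h+B_2\dot h+\nabla\cdot(T_h\dot v)=F_2,\qquad \int_0^1\dot h\,da=0,
\end{cases}
\end{equation}
where $B_1\dot v=\sum_jT_{\partial_{x_j}v}\dot v_j+\Omega\dot v^\perp$ and $B_2=T_{\nabla\cdot v}$. We normalize $\dot p$ to have mean zero and put
$$
\cF=\sum_{i\leq1,\ j\leq12}\|\partial_t^i\partial_a^j(F_1,F_2)\|_0 .
$$

\begin{proposition}\label{linear}
Assume \eqref{hyp} and let $\beta$ be large. Every regular solution of \eqref{lin} with $\dot v=\dot h=\partial_t\dot h=0$ at $t=0$ satisfies
$$
\sup_{0\leq t\leq T}|(\dot v,\dot h)(t)|_{\rho_1}\lesssim\sqrt T\,\cF .
$$
\end{proposition}

\begin{proof}
Let $Z=\int_0^a\dot h$ and $w=DZ$. These functions satisfy the assumptions of Proposition \ref{key}. Let $N$ be as in \eqref{defN}. From $DZ'=w'-\Gamma Z$ and $DZ''=w''-2\Gamma Z'-\Gamma'Z$ we get
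\begin{equation}\label{crude}
\|w\|_{-1}+\|w''\|_{-4/3}+\|Z'\|_{-2/3}+\|Z''\|_{-4/3}\lesssim N .
\end{equation}

\medskip
\noindent{\bf Step 1. The scalar equation.} Put $y=\nabla\cdot(T_h\dot v)$, $\Delta_h=\nabla\cdot T_h\nabla$ and $Q=\nabla\Delta^{-1}T_{1/h}\in\Psi^{-1}$. We split
$$
\dot v=Qy+v^\circ .
$$
By Lemma \ref{calc}(ii), $(1-Q\nabla\cdot T_h)\nabla\in\Psi^0$. We apply $1-Q\nabla\cdot T_h$ and $\nabla\cdot T_h$ to the first equation of \eqref{lin}. For some $B\in\Psi^1$,
\begin{align}
Dv^\circ&=\Psi^0\dot v+\Psi^0\dot p+\Psi^0F_1,\label{vo}\\
Dy+\Delta_h\dot p&=BQy+Bv^\circ+\Psi^1F_1 .\label{yeq}
\end{align}
The second equation of \eqref{lin} reads
\begin{equation}\label{yform}
y=F_2-w'+\Gamma Z-B_2Z' .
\end{equation}
We insert \eqref{yform} into \eqref{yeq} and use $DZ=w$ and $DZ'=w'-\Gamma Z$. The result is
\begin{equation}\label{star}
Dw'-\Gamma w=\Delta_h\dot p+SZ+\Psi^0w'+\Psi^0Z'+\Psi^1v^\circ+F_3 .
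\end{equation}
Here $S=[D,\Gamma]+(B_2-BQ)\Gamma$ is a scalar operator in $\Psi^1$, and $\|F_3\|_{-1}+\|F_3'\|_{-1}\lesssim\cF$.

\medskip
\noindent{\bf Step 2. The estimate of $\dot p$, $\dot v$ and $v^\circ$.} We integrate \eqref{star} in $a$. The left side gives $-2\int_0^1\Gamma w\,da$. Also $\int_0^1\Delta_h\,da=\Delta$, because $\int_0^1h\,da=1$. Using \eqref{crude}, \eqref{vo} and \eqref{yform} as well, we obtain
$$
\|\dot p\|_0+\|\dot v\|_0\lesssim N+\|v^\circ\|_0+\cF,\qquad
\beta\|v^\circ\|_{1/3}\lesssim\|\dot p\|_0+\|\dot v\|_0+\cF .
$$
Differentiating the first equation of \eqref{lin} and \eqref{vo} in $a$ gives
$$
\beta\|\dot v'\|_{-2/3}\lesssim\|\dot v\|_0+\cF,\qquad
\beta\|(v^\circ)'\|_{-1/3}\lesssim\|v^\circ\|_{1/3}+\|\dot v'\|_{-2/3}+\|\dot v\|_0+\|\dot p\|_0+\cF .
$$
For large $\beta$ it follows that
\begin{equation}\label{aux}
\|\dot p\|_0+\|\dot v\|_0+\|v^\circ\|_{1/3}+\|(v^\circ)'\|_{-1/3}\lesssim N+\cF .
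\end{equation}

\medskip
\noindent{\bf Step 3. The estimate of $N$.} We apply $\partial_a+T_\mu$ to \eqref{star}. The left side becomes $\cL w+\Psi^0w'+\Psi^0w$. Since $h'+\mu h=0$ and $\dot p'=0$, the pressure term becomes $\Psi^1\dot p$. By \eqref{crude} and \eqref{aux},
$$
\|\cL w-(SZ)'\|_{-4/3}\lesssim N+\cF .
$$
Proposition \ref{key} now gives $N\lesssim\cF$. In particular $\|\dot p\|_0+\|\dot v\|_0\lesssim\cF$.

\medskip
\noindent{\bf Step 4. The estimate of higher derivatives in $a$.} We apply $\partial_a^j$, $1\leq j\leq12$, to the two evolution equations in \eqref{lin}. The pressure disappears. Each Leibniz term is an operator of order at most one in $x$ acting on a lower $a$-derivative of the unknown or, in the second equation, on $\partial_a^i\dot v$ with $i\leq j$. We put the coefficient in $L^\infty_a$, except when it carries twelve $a$-derivatives. In that case we put the unknown in $L_a^\infty$ and use $H^1\subset L^\infty$. Lemma \ref{inverse} and induction on $j$ give
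$$
\|\partial_a^j\dot v\|_{-j}+\|\partial_a^j\dot h\|_{-j-1}\lesssim\cF,\qquad 0\leq j\leq12 .
$$
By the equations, $\|\partial_t\partial_a^j(\dot v,\dot h)\|_{-14}\lesssim\cF$ for these $j$. Since $\rho-\beta t\geq\rho_1+c_*\rho$, the Cauchy--Schwarz inequality in $(t,\xi)$ gives $\int_0^T|\partial_t(\dot v,\dot h)|_{\rho_1}dt\lesssim\sqrt T\,\cF$.
\end{proof}

\subsection{The approximate system}

For $0<\epsilon\leq1$ we consider
\begin{equation}\label{approx}
\begin{cases}
\partial_tv+Ev+v\cdot\nabla v+\Omega v^\perp+\nabla p=0,\qquad p'=0,\\
\partial_th+E(h-1)+\nabla\cdot(hv)=0,\\
\int_0^1h\,da=1,\qquad \nabla\cdot\int_0^1hv\,da=0 .
\end{cases}
\end{equation}
Let $A_\delta$ be the Banach algebra with norm $\sum_\xi\jp\xi e^{\delta|\xi|}\|\hat f(\xi)\|_{H^{12}}$. We write $U=(v,h)$.

\begin{lemma}\label{local}
For every $B_0>0$ there is $\lambda_0=\lambda_0(B_0)$ with the following property. Suppose that $U_0$ satisfies the two constraints in \eqref{approx}, that $\|U_0\|_{A_0}\leq B_0$, and that $U_0\in A_\delta$ for some $\delta>0$. Then \eqref{approx} has a solution in $C([0,t_0];A_{\delta'})$ with datum $U_0$, for some $\delta'>0$. The time $t_0>0$ depends only on $B_0,\epsilon,\Omega$.
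\end{lemma}

\begin{proof}
Choose $\delta'$ so that $\|U_0\|_{A_{\delta'}}\leq2B_0$. Let $I=\nabla\cdot\int_0^1hv\,da$. We drop the constraints, put $I$ on the right side of the equation for $h$, and define $p$ by
$$
-\Delta p=\nabla\cdot\int_0^1\Big(\nabla\cdot(hv\otimes v)+\Omega hv^\perp-vI+\big[hEv+vE(h-1)-E(hv)\big]\Big)da .
$$
The system takes the form $\partial_tU+\lambda_0KU=N_1(U)+N_0(U)$. The part $N_1$ does not depend on $\lambda_0$. It consists of polynomial terms with exactly one derivative, composed with bounded Fourier multipliers and averages in $a$. The part $N_0$ contains $(\lambda_0K-E)U$, a constant, the Coriolis terms and the contribution of the square bracket. It is Lipschitz on bounded sets of $A_{\delta'}$, because
$$
0\leq\lambda_0K-E\leq\lambda_0/\epsilon,\qquad |E(\xi)+E(\eta)-E(\xi+\eta)|\leq3\lambda_0\min(\jp\xi,\jp\eta).
$$

The solution of $\partial_tU+\lambda_0KU=F$ satisfies
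$$
\sup_t\|U\|_{A_{\delta'}}+\lambda_0\int_0^{t_0}\|KU\|_{A_{\delta'}}dt\leq2\|U_0\|_{A_{\delta'}}+2\int_0^{t_0}\|F\|_{A_{\delta'}}dt .
$$
Consider the ball of radius $8B_0$ for the norm on the left. On it the Duhamel map has Lipschitz constant at most $C(B_0)/\lambda_0+C(B_0,\lambda_0,\epsilon,\Omega)t_0$. We choose $\lambda_0$ large and then $t_0$ small, and obtain a fixed point.

The equation for $h$ gives $(\partial_t+E)\int_0^1(h-1)\,da=0$, so $\int_0^1h\,da=1$. The definition of $p$ then gives $(\partial_t+E)I=0$, so $I=0$. Hence the fixed point solves \eqref{approx}.
\end{proof}

\subsection{Existence and uniqueness}

\begin{proof}[The proof of Theorem {\rm\ref{thm1}}]
We take $\varepsilon_0$ as in Section \ref{sec3}, and $\rho=r/2$.

\medskip
\noindent{\bf Step 1. The uniform estimate.} Let $u_0^\epsilon$ be the truncation of $u_0$ to the frequencies $|\xi|\leq1/\epsilon$. It satisfies the compatibility condition. For small $\epsilon$ we have $\|u_0^\epsilon-U_0^*\|_{C^{10}}\leq2\varepsilon_0$. We solve \eqref{approx} with datum $(u_0^\epsilon,1)$ under the bootstrap assumption
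\begin{equation}\label{boot}
|U(t)-U(0)|_{\rho_1}\leq\delta_0 .
\end{equation}
Here $\delta_0=\delta_0(\rho,\varepsilon_0)$ is so small that \eqref{boot} implies the second line of \eqref{hyp} with $3\varepsilon_0$ in place of $4\varepsilon_0$.

Assumption \eqref{boot} gives $\|U\|_{A_0}\leq B_0$ for some $B_0=B_0(\rho,A)$, and we fix $\lambda_0=\lambda_0(B_0)$. By Lemma \ref{local}, a regular solution exists as long as \eqref{boot} holds. The equations and the formula for $p$ bound $\partial_t^iU$, $i\leq3$, in $|\cdot|_{r'}$ for every $r'<\rho_1$, uniformly in $\epsilon$. Thus \eqref{hyp} holds with $M$ independent of $\epsilon$. We fix $\beta$ as in Proposition \ref{linear}.

Suppose that \eqref{boot} holds on $[0,T]$, where $T\leq\min(1,c_*\rho/\beta)$. Put
$$
h_0=1-t\,\nabla\cdot u_0^\epsilon,\qquad \dot v=v-u_0^\epsilon,\qquad \dot h=h-h_0 .
$$
Then $\dot v=\dot h=\partial_t\dot h=0$ at $t=0$. By Bony's decomposition, $(\dot v,\dot h,p)$ solves \eqref{lin} with
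\begin{align*}
F_1&=-(D+B_1)u_0^\epsilon-\sum_j\mathcal R(v_j,\partial_{x_j}v),\\
F_2&=-\partial_th_0-E(h_0-1)-\nabla\cdot\big(T_vh_0+T_hu_0^\epsilon+\mathcal R(h,v)\big).
\end{align*}
The datum is bounded at radius $2\rho$, and $(1-3c_*)\rho<\rho_1$. These two gaps absorb all derivatives. By Lemma \ref{para}, $(F_1,F_2)$ and its time derivative are therefore bounded in $|\cdot|_\rho$. Hence $\cF\lesssim\sqrt T$, and Proposition \ref{linear} gives
$$
\sup_{t\leq T}|U(t)-U(0)|_{\rho_1}\leq CT .
$$
This improves \eqref{boot} when $CT\leq\delta_0/2$. By continuity, the approximate solutions exist and satisfy \eqref{boot} up to a time $T=T(\kappa,\Omega,r,A)>0$.

\medskip
\noindent{\bf Step 2. Existence.} By the Arzel\`a--Ascoli theorem, a subsequence converges as $\epsilon\to0$ to a solution of \eqref{SL} satisfying \eqref{boot}. By \eqref{pressure}, $\nabla p$ is continuous in $t$ and uniformly $G^3$ in $x$.

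It remains to obtain Gevrey regularity in $a$. Let $X(t;y,a)$ be the flow of $v(\cdot,\cdot,a)$. It solves
$$
\partial_t^2X+\Omega(\partial_tX)^\perp=-\nabla p(t,X),\qquad X(0)=y,\quad \partial_tX(0)=u_0(y,a).
$$
So $X$ and $\partial_tX$ are uniformly $G^3$ in $(y,a)$. We have $v(t,X,a)=\partial_tX$ and $h(t,X,a)=1/\det\nabla_yX$. Hence $(v,h)$ is uniformly $G^3$ in $(x,a)$, and it defines a $G^3$ solution of \eqref{PE}.

\medskip
\noindent{\bf Step 3. The estimate of differences.} Let $U^1,U^2$ be two solutions of \eqref{SL} with the same initial value of $h$. Assume that both are bounded in $|\cdot|_{2\rho}$ for some $\rho>0$. Assume also that their mean $(v,h)$ satisfies the second line of \eqref{hyp}; the first line then follows from the equations. We take $\epsilon=0$, so that $E=0$.

The nonlinearity is quadratic, so $Y=U^1-U^2$ solves exactly the linearization of \eqref{SL} at $(v,h)$. Let $Y(0)=(y_0,0)$. Then
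$$
(\dot v,\dot h)=Y-(y_0,-t\,\nabla\cdot y_0)
$$
solves \eqref{lin} with the initial conditions of Proposition \ref{linear}. The source consists of terms in which the operators of \eqref{lin} act on $(y_0,-t\nabla\cdot y_0)$, and of terms $T_bf$ and $\mathcal R(b,f)$. In the latter, $b$ is a component of $Y$ or $\nabla Y$, and $f$ is a component of $(v,h)$ or $\nabla(v,h)$.

By the equations and \eqref{pressure}, $|\partial_tY|_{r'}\lesssim|Y|_{\rho_1}$ for $r'<\rho_1$. Lemma \ref{para} then gives $\cF\lesssim\sqrt T\,(|y_0|_{2\rho}+\sup_t|Y|_{\rho_1})$. By Proposition \ref{linear}, for small $T$,
\begin{equation}\label{diff}
\sup_{t\leq T}|Y(t)|_{\rho_1}\lesssim|y_0|_{2\rho}.
\end{equation}

For two solutions from Step 2, the assumptions hold with $\rho$ replaced by one half of the former $\rho_1$. Returning to the variable $z$ and decreasing $T$, we obtain \eqref{Lip}.

Finally, let $U^1$ be the solution from Step 2, and suppose that another $G^3$ solution agrees with it up to a time $t_1<T$. Then it has semi-Lagrangian variables $U^2$ on a longer interval. After decreasing $\rho$, both $U^1$ and $U^2$ are bounded in $|\cdot|_{2\rho}$. By continuity their mean satisfies \eqref{hyp} for a short time after $t_1$. The estimate \eqref{diff}, with initial time $t_1$ and $y_0=0$, shows that they agree beyond $t_1$. Thus the solution is unique on $[0,T]$.
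\end{proof}

\appendix

\section{The linearized equation in the case of $\Omega\neq0$}\label{secA}

In this appendix we prove Theorem \ref{thm2}. The instability is located at an extremum of $\e\cdot U^*$, which the rotation moves through the layer. It resembles the instability of ring distributions in magnetized plasmas \cite{DGH}. The growth rate is given by a zero of the following function.

\begin{lemma}\label{zero}
The function $\Phi(\zeta)=\int_0^\infty s^{1/2}e^{-\zeta s+is^3/3}ds$ has a simple zero with $\re\zeta>0$.
\end{lemma}

\begin{proof}
Let $\zeta=in^{2/3}+n^{-1/3}(\zeta'+\log n)$, where $\zeta'$ is bounded and $n\to\infty$ in $3\pi\mathbb N$. Rescaling gives
$$
\Phi(\zeta)=n^{1/2}\int_0^\infty s^{1/2}e^{-(\zeta'+\log n)s}e^{in(s^3/3-s)}ds .
$$
Each derivative of $e^{-(\zeta'+\log n)s}$ costs only a factor $\log n$. So the endpoint expansion at $s=0$ and the stationary phase expansion at $s=1$ are valid to all orders, and the rest of the integral is $O(n^{-\infty})$. The two points contribute to the integral
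$$
\tfrac12\sqrt\pi\,e^{-3\pi i/4}n^{-3/2}(1+o(1))\qquad\text{and}\qquad
\sqrt{\pi/n}\;e^{i\pi/4}e^{-2in/3}\,n^{-1}e^{-\zeta'}(1+o(1)).
$$
Therefore $n\Phi(\zeta)\to\sqrt\pi e^{i\pi/4}(e^{-\zeta'}-\frac12)$, locally uniformly in $\zeta'$. The limit has a simple zero at $\zeta'=\log2$, and Hurwitz's theorem applies.
\end{proof}

\begin{proof}[The proof of Theorem {\rm\ref{thm2}}]
Rational directions are dense. We can therefore choose $a_0\in(0,1)$ and a rational direction $\e$ such that
$$
\e\cdot U^*(t,a)=-\cos\big(\kappa(a-a_0)+\Omega t\big).
$$
Put $\ell(a)=1-\cos\kappa(a-a_0)$. Choose a real $\phi\in G^3$ that vanishes near $a_0$, with $\int\phi=0$ and $\int\phi\,\ell^{-2}\neq0$. It is enough to consider small $T$.

\medskip
\noindent{\bf Step 1. The equation for the pressure.} For the single mode $e^{ik\e\cdot x}$, the linearized problem is an ordinary differential equation in $L^2(0,1)$. Its pressure satisfies $|\dot p|\lesssim\|\dot u\|_{L^2}$, uniformly in $k$. Let $(\partial_t+U^*\cdot\nabla)Z=\dot u_3$ with $Z(0)=0$. Then $\dot v=\dot u+Z\partial_aU^*$ and $\dot h=Z'$ satisfy
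$$
(\partial_t+ik\,\e\cdot U^*)\dot v+\Omega\dot v^\perp=-ik\dot p\,\e,\qquad
(\partial_t+ik\,\e\cdot U^*)\dot h=-ik\,\e\cdot\dot v,\qquad \int_0^1\dot h\,da=0 .
$$
Put $\mathfrak s(t)=\Omega^{-1}\sin\Omega t$, $\Theta(t,a)=\int_0^t(1+\e\cdot U^*)$ and $\dot p=e^{ikt}P$. We solve the first two equations and insert the result into the third:
\begin{equation}\label{volterra}
\int_0^t\mathfrak s(t-s)\int_0^1e^{-ik(\Theta(t)-\Theta(s))}da\;P(s)\,ds=-\frac ik\,\mathfrak s(t)\int_0^1e^{-ik\Theta(t)}\phi\,da .
\end{equation}
Multiplying by a function $g(t)$ and integrating over $[0,T]$ gives
\begin{equation}\label{dual}
\int_0^TP\,\mathcal Kg\,ds=-\frac ik\int_0^1\phi\int_0^Tg\,\mathfrak s\,e^{-ik\Theta}dt\,da,
\end{equation}
where
$$
\mathcal Kg(s)=\int_0^{T-s}\mathfrak s(r)g(s+r)\int_0^1e^{-ik(\Theta(s+r)-\Theta(s))}da\,dr .
$$
We construct $g$ such that $\mathcal Kg$ is extremely small.

\medskip
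\noindent{\bf Step 2. The symbol of $\mathcal K$.} Let $\varrho(r)=2\Omega^{-1}\sin(\Omega r/2)$, $\theta_-(t)=\Omega t-\kappa a_0$ and $\theta_+=\theta_-+\kappa$. Define
$$
m(s,\lambda)=\int_0^T\mathfrak s(r)e^{-\lambda r}\int_{\theta_-(s+r/2)}^{\theta_+(s+r/2)}e^{-ik(r-\varrho(r)\cos\theta)}d\theta\,dr .
$$
Below, $\lambda/k^{1/3}$ stays in a compact subset of the open right half-plane. Then for $0\leq s\leq T$,
\begin{equation}\label{action}
\kappa\,\mathcal K(e^{-\lambda\,\cdot})(s)=e^{-\lambda s}m(s,\lambda)+O(e^{-ck^{1/3}}).
\end{equation}

Let $\theta_0=\frac\kappa2\min(a_0,1-a_0)$, and let $m_0(\lambda)$ be the contribution of $|\theta|\leq\theta_0$. It does not depend on $s$. The integral $\int_{-\theta_0}^{\theta_0}e^{-ik\varrho(1-\cos\theta)}d\theta$ is $O((k\varrho)^{-1/2})$. As $k\varrho\to\infty$ it is asymptotic to $e^{-i\pi/4}(2\pi/k\varrho)^{1/2}$. Also $r-\varrho(r)=\Omega^2r^3/24+O(r^5)$. By dominated convergence,
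$$
k\,m_0(k^{1/3}\zeta)\to\sqrt{2\pi}\,e^{-i\pi/4}\int_0^\infty s^{1/2}e^{-\zeta s-i\Omega^2s^3/24}ds,
$$
locally uniformly in $\re\zeta>0$. Up to scaling and complex conjugation, the limit is a multiple of $\Phi$. By Lemma \ref{zero} and Hurwitz's theorem, $m_0$ has a zero $\lambda_k$ such that $\lambda_k/k^{1/3}$ converges to a point of the open right half-plane. For some small $\delta>0$,
\begin{equation}\label{m0}
|m_0(\lambda)|\geq ck^{-4/3}|\lambda-\lambda_k|\qquad\text{for }|\lambda-\lambda_k|\leq2\delta k^{1/3}.
\end{equation}

On each of the two remaining $\theta$-intervals we use an affine parameter in $[0,1]$. The phase becomes $-kr\tilde\ell$. The function $\tilde\ell$ is holomorphic in $(r,s)$ for $|r|,|s|\leq4T$, real for real arguments, and within $O(T)$ of a real number not less than $1-\cos\theta_0$. We deform the segment $[0,T]$ into the segment $[0,Te^{-i\pi/4}]$ followed by a circular arc.

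For real $s$ we have $\im(r\tilde\ell)\leq-c|\im r|$ on the arc. So the arc contributes $O(e^{-ck^{1/3}})$. On the new segment the integrand is $O(|r|e^{-ck|r|})$, for complex $s$ as well. Hence, for real $|s|\leq2T$,
\begin{equation}\label{m1}
m(s,\lambda)=m_0(\lambda)+m_1(s,\lambda)+O(e^{-ck^{1/3}}),
\end{equation}
where $m_1$ is holomorphic in $(s,\lambda)$ and $|m_1|\leq Ck^{-2}$ for $|s|<4T$.

\medskip
\noindent{\bf Step 3. The test function.} Choose $3\tau<b<b'<1$ with $b>0$. Let $\varsigma$ be a $2\pi$-periodic function of Gevrey class $1/b'$, with $\varsigma(s)=s$ on $[0,T]$ and $|\varsigma|\leq2T$. The Fourier coefficients of $s\mapsto m_1(\varsigma(s),\lambda)$ satisfy
$$
\sum_ne^{|n|^b}\sup_\lambda|\hat m_1(n,\lambda)|\leq Ck^{-2}.
$$
Let $n_0=\lfloor\delta k^{1/3}\rfloor$. We look for $g(t)=\sum_{|n|\leq n_0}g_ne^{-(\lambda-in)t}$, with $g_0=1$ and $|\lambda-\lambda_k|\leq\frac12$, such that
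\begin{equation}\label{galerkin}
m_0(\lambda-in)g_n+\sum_{|j|\leq n_0}\hat m_1(n-j,\lambda-ij)g_j=0,\qquad |n|\leq n_0 .
\end{equation}

By \eqref{m0}, $|m_0(\lambda-in)|\geq ck^{-4/3}/2$ for $n\neq0$. The equations with $n\neq0$ can therefore be solved by a Neumann series in $\ell^1$ with the weight $e^{|n|^b}$. The solution is holomorphic in $\lambda$ and satisfies $\sum_{n\neq0}e^{|n|^b}|g_n|\leq Ck^{-2/3}$. The equation with $n=0$ becomes $m_0(\lambda)+O(k^{-2})=0$. It has a root in $|\lambda-\lambda_k|<\frac12$, by \eqref{m0} and Rouch\'e's theorem.

For $|n|>n_0$, the sums over $j$ in \eqref{galerkin} add up to at most $Ce^{-n_0^b}$. With \eqref{action} and \eqref{m1} we conclude that, on $[0,T]$,
\begin{equation}\label{gprop}
|\mathcal Kg|\leq Ce^{-ck^{b/3}},\qquad g(0)=1+o(1),\qquad |\partial_t^jg(t)|\leq Ck^{j/3}e^{-ck^{1/3}t}\quad(j\leq3).
\end{equation}

\medskip
\noindent{\bf Step 4. The lower bound.} On the support of $\phi$ we have $\partial_t\Theta\geq c$ and $\partial_t\Theta(0,a)=\ell(a)$. Three integrations by parts and \eqref{gprop} give
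$$
\int_0^Tg\,\mathfrak s\,e^{-ik\Theta}dt=-\frac{g(0)}{k^2\ell^2}+O(k^{-8/3}).
$$
So the right side of \eqref{dual} has modulus at least $ck^{-3}$. By \eqref{gprop},
$$
\sup_{t\leq T}\|\dot u\|_{L^2}\geq c\sup_{t\leq T}|P|\geq ck^{-3}e^{ck^{b/3}}\geq\exp(k^\tau)
$$
for large $k$.

The last assertion follows by the usual linearization argument \cite{GT}. Suppose that \eqref{Lip} holds near $U_0^*$ with $|\cdot|_{\sigma,r'}$, where $\sigma>3$. For fixed $k$ and small $\eta$, let $u^\eta$ be the solution with datum $U_0^*+\eta\re\dot u(0)$. By Theorem \ref{thm1}, it exists on a time interval that does not depend on $k$ or $\eta$. The quotients $(u^\eta-U^*)/\eta$ are bounded in $L^\infty H^1$ by $C\exp(r'\jp k^{1/\sigma})$. As $\eta\to0$, a subsequence converges weakly to a solution of the linearized problem. Its mode $k\e$ is $\dot u/2$. This contradicts the lower bound when $1/\sigma<\tau<1/3$ and $k$ is large.
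\end{proof}

\end{document}
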